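\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,total={6in,9.5in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\LL}{LL}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\eL}{\mathrm{L}}
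\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oX}{\overline{X}}
\newcommand{\gen}{\mathrm{gen}}

\begin{document}

\title{Cohomology of $p$-adic Deligne--Lusztig varieties for $GL_n$\\ and the local Langlands correspondence in families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
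The $p$-adic Deligne--Lusztig space of Coxeter type for $\mathbf{GL}_n$ attaches a complex of smooth representations to each character of an unramified elliptic torus. Löwit showed that for $p>n$ and modulo $\ell$ characters in strongly general position, its Euler characteristic realizes Vignéras's correspondence. We remove both hypotheses and work with the individual cohomology groups. For every $p$ and every character with values in any $\Zl$-algebra, the top cohomology is a co-Whittaker module which realizes the local Langlands correspondence for an explicit family of Weil representations. The modulo $\ell$ Euler characteristic has finite length exactly when the character lifts to one in general position. It is then, up to sign, the predicted irreducible cuspidal representation, which need not be supercuspidal.
\end{abstract}

\section{Introduction}

\subsection{Context and history}

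Deligne and Lusztig \cite{DL76} found the representations of finite reductive groups in the cohomology of varieties attached to maximal tori. Lusztig \cite{Lus79} proposed to do the same over a non-archimedean local field $K$ of residue characteristic $p$. The basic example is $G=\mathbf{GL}_n(K)$ with the torus $T=L^\times$, where $L/K$ is unramified of degree $n$. Here one has a space $\dot X$ with an action of $G\times T$, and a character $\theta$ of $T$ cuts out a complex of $G$-representations in its cohomology. This should correspond to the Weil representation $\sigma(\theta)=\Ind_{\cW_L}^{\cW_K}(\mu\theta)$, where $\mu$ is the unramified character sending a uniformizer to $(-1)^{n-1}$.

One says that $\theta$ is in \emph{general position} if its stabilizer in $\Gal(L/K)$ is trivial, and in \emph{strongly general position} if this already holds for its restriction to the principal units. Chan and Ivanov \cite{CI23} confirmed the expectation over $\Ql$ for $p>n$ and strongly general position. Löwit reduced their result modulo a prime $\ell\neq p$.

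\begin{theorem}[{\cite[Theorem 1.2]{Low24}}]\label{thm:lowit}
Let $p>n$ and let $\psi\colon T\to\Fl^\times$ be in strongly general position. Then the Euler characteristic $[H^\bullet_c(\dot X,\Fl)_{\eL\psi}]$ is, up to sign, the supercuspidal representation attached to $\sigma(\psi)$ by Vignéras.
\end{theorem}

Much has been learned since, also for other groups. Over $\Ql$, deep level Deligne--Lusztig representations have been decomposed and compared with Yu's construction \cite{Cha24,Nie24,LN25,Tak26}. Liu, Nie and Yu \cite{LNY26} prove for all $p$ that characters in general position give irreducible supercuspidal representations. For modular coefficients, the closest work is that of Ivanov and Nie \cite{IN25}. They prove concentration in one degree under a non-singularity hypothesis. Using work of Feng \cite{Fen24}, they also identify the Langlands parameter for toral characters, which for $\mathbf{GL}_n$ are those in strongly general position.

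These identifications of a Langlands parameter concern a single supercuspidal representation. Outside general position the cohomology groups have infinite length, so a statement for all characters must have a different form.

\subsection{Our approach and results}

Such a statement is provided by the local Langlands correspondence in families of Emerton and Helm \cite{EH14}. Let $\Lambda$ be a commutative $\Zl$-algebra, say with connected spectrum, and let $\theta\colon T\to\Lambda^\times$ be any smooth character. Writing $\varphi$ for the Frobenius of $L/K$, put
\[
B_\theta=\Lambda[z_1,\dots,z_{n-1}]\big/\big(z_j\cdot(\theta(\varphi^jt)-\theta(t))\ :\ t\in T,\ 0<j<n\big).
\]
Over this ring lives an $n$-dimensional Weil representation $\rho_\theta$. Inertia acts diagonally through the Galois conjugates of $\theta$, and a Frobenius element acts by a companion matrix with entries $\pm z_j$. At the origin $z_1=\dots=z_{n-1}=0$ one recovers $\sigma(\theta)$.

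On the geometric side, let $M(\theta)$ be the highest nonzero cohomology group of $\RG(\dot X,\Lambda)_{\eL\theta}$. We use cohomology without supports, as in \cite[\S6.5]{Low24}, so that degrees are well defined.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:introA}
Let $K$, $n$, $\ell\ne p$, $\Lambda$ and $\theta$ be arbitrary.
\begin{itemize}
\item[(1)] We have $\End_{\Lambda[G]}M(\theta)\cong B_\theta$, and $M(\theta)$ is a co-Whittaker $B_\theta[G]$-module.
\item[(2)] At every $\Ql$-point or $\Fl$-point $x$ of $B_\theta$, the fibre of $M(\theta)$ has a unique irreducible quotient. It is the generic representation attached to the semisimplification of $\rho_{\theta,x}$ by the usual, respectively the modular, local Langlands correspondence.
\item[(3)] Let $\Lambda=\Ql$ or $\Fl$, and let $e$ be the order of the stabilizer of $\theta$. Then $\RG(\dot X,\Lambda)_{\eL\theta}$ has exactly $e$ nonzero cohomology groups, and their irreducible subquotients have semisimple parameters among those of the $\rho_{\theta,x}$. For $e=1$ the complex is, with or without compact supports, a shift of the supercuspidal representation attached to $\sigma(\theta)$.
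\end{itemize}
\end{theorem}

The argument does not use types or Howe factorizations. We compute the eigenspaces of a maximal unipotent subgroup on the cohomology, and find tensor products of geometric Gauss sums. At level one this goes back to Lusztig \cite{Lus76} and Bonnafé--Rouquier \cite{BR06}; unipotent quotients at deeper level were used in \cite{CI23} to prove cuspidality. We then compute Jacquet modules on the boundary of a partial compactification modelled on \cite[\S9]{DL76}. The main geometric point is that one Whittaker vector generates the top cohomology and has no residue outside the big cell. This lets us show that the elements $z_j$ of the Bernstein centre over $\Ql$ preserve the integral cohomology.

\subsection{Consequences and further questions}

Theorem \ref{thm:introA} determines the exact range of Theorem \ref{thm:lowit}: its conclusion holds, with ``cuspidal'' in place of ``supercuspidal'', whenever its statement makes sense.

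\begin{theorem}[Theorem \ref{thm:euler}]
Let $p$ and $\psi\colon T\to\Fl^\times$ be arbitrary. The class $[H_c^\bullet(\dot X,\Fl)_{\eL\psi}]$ is defined in the Grothendieck group of finite length representations if and only if $\psi$ lifts to a $\Ql$-character in general position. In that case it is, up to sign, the irreducible cuspidal representation with semisimple parameter $\sigma(\psi)^{\mathrm{ss}}$.
\end{theorem}

For the universal character, $M(\theta)$ is moreover torsion-free over the reduced ring $B_\theta$. Together with Theorem \ref{thm:introA}, this gives the properties by which Emerton and Helm characterize their correspondence over complete local rings, up to normalization. Its existence is a theorem of Helm and Moss \cite{Hel16,HM18}. We do not use that theorem, so for the families $\rho_\theta$ we obtain an independent geometric construction, valid also when $K$ has positive characteristic. Over $\Ql$ the shape of the answer is suggested by the results of \cite{BH03,CS18} on the Gelfand--Graev representation.

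Like \cite{Low24}, we only treat the split group, and Whittaker models are essential to the method. We leave open the case of inner forms, and a finer description of the lower cohomology groups.

\subsection{Structure of this article}

In \S\ref{sec:whittaker} we study Whittaker coinvariants of compactly induced representations. In \S\ref{sec:characters} we recall the local Langlands correspondence and construct $\rho_\theta$. The geometry is done in \S\ref{sec:finite}, at finite level. In \S\ref{sec:whole} we pass to the whole space and prove the two theorems above.

\subsection{Notation}

The field $K$ has integers $\cO$, uniformizer $\varpi$ and residue field $\F_q$. We write $K_m$ for its unramified extension of degree $m$, so $L=K_n$. Let $Z$ be the centre of $G$, and put $G_\cO=\mathbf{GL}_n(\cO)$, $T_\cO=\cO_L^\times$, $T^h=1+\varpi^h\cO_L$, $G_h=\mathbf{GL}_n(\cO/\varpi^h)$ and $T_h=T_\cO/T^h$.

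Coefficient rings $\Lambda$ are commutative $\Zl$-algebras, and maps between them are $\Zl$-linear. The letter $k$ stands for $\Ql$ or $\Fl$. All representations are smooth. We fix $\sqrt q\in\Zl$ to normalize Jacquet functors and parabolic induction, and denote the latter by $\times$.

\section{Whittaker coinvariants of smooth representations}\label{sec:whittaker}

We collect the facts which let us study a representation through its unipotent eigenspaces. The coefficient ring $\Lambda$ is arbitrary.

\subsection{Unipotent eigenspaces}

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis and $U\subset G$ the \emph{lower} triangular unipotent subgroup. For $0<i<n$, let $H_iN_i$ be the Levi decomposition of the stabilizer of $\langle\mathbf e_1,\dots,\mathbf e_i\rangle$, and $J_i$ its Jacquet functor. The opposite radical $\oN_i\subset U$ is conjugate to $N_{n-i}$ by a permutation matrix. Let $Q\supset U$ be the mirabolic subgroup of matrices with first row $(1,0,\dots,0)$. A subscript $\cO$ means intersection with $G_\cO$.

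Fix $\Psi\colon K\to\Zl^\times$ trivial on $\cO$ but not on $\varpi^{-1}\cO$. For $c\in K^{n-1}$ put
\[
\xi_c(u)=\Psi\Big(\sum_jc_ju_{j+1,j}\Big)\quad(u\in U),\qquad b(c_j)=\max(0,-\val c_j).
\]
For a representation $W$ of $G_\cO$, or a complex of such, $W^{\xi_c}$ denotes the eigenspace of $U_\cO$, and $W_{N_i}$ the coinvariants of $N_{i,\cO}$. These groups are pro-$p$, so both functors are exact and commute with change of coefficients. Conjugation by diagonal matrices shows that $W^{\xi_c}$ depends up to isomorphism only on the integers $b(c_j)$. If $b(c_j)=0$, then $W^{\xi_c}$ is fixed by $\oN_{j,\cO}$. We then call its elements \emph{degenerate} eigenvectors.

Fix $\xi=\xi_c$ with all $c_j\neq0$. The $(U,\xi)$-coinvariants of $\pi$ are denoted $\Wh(\pi)$, and the class of a vector $v$ is denoted $[v]$. The functor $\Wh$ is exact. Following \cite{Hel16}, a $B[G]$-module is \emph{co-Whittaker} if it is admissible over $B$, its $\Wh$ is free of rank one, and every nonzero quotient has nonzero $\Wh$.

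Write $\cInd W=\Lambda[G]\otimes_{\Lambda[G_\cO]}W$ and $\xi^\lambda(u)=\xi(\varpi^\lambda u\varpi^{-\lambda})$. The Iwasawa decomposition gives
\begin{equation}\label{eq:iwasawa}
\Wh(\cInd W)=\bigoplus_{\lambda\in\Z^n}\varpi^\lambda\otimes W^{\xi^\lambda},\qquad
J_i(\cInd W)\cong\cInd_{H_{i,\cO}}^{H_i}W_{N_i}.
\end{equation}
Here $\xi^\lambda$ has parameters $c_j\varpi^{\lambda_{j+1}-\lambda_j}$. The first formula holds for every $\xi_c$, and also for $H_i$. It holds for $Q$ with the sum restricted to $\lambda_1=0$.

\begin{lemma}\label{lem:detect}
\begin{itemize}
\item[(1)] A nonzero representation of $Q$ or $G$ has nonzero $(U,\xi_c)$-coinvariants for some $c\in K^{n-1}$. In particular, if $\Wh(\pi)=0$ and $\pi_{\oN_j}=0$ for all $j$, then $\pi=0$.
\item[(2)] A nonzero representation $W$ of $G_\cO$ has $W^{\xi_c}\neq0$ for some $c$. The same holds for $H_{i,\cO}$ and the restrictions of the $\xi_c$ to $U\cap H_{i,\cO}$.
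\end{itemize}
\end{lemma}
\begin{proof}
Part (1) follows by iterating the Bernstein--Zelevinsky filtration by derivatives \cite[\S3]{BZ77}; for general coefficients see \cite[III.1]{Vig96} and \cite[\S3.1]{EH14}. For (2), apply (1) to $\cInd W$ and use \eqref{eq:iwasawa}. For $H_{i,\cO}$, treat its two factors in turn.
\end{proof}

\subsection{Subrepresentations killed by a Jacquet functor}

\begin{lemma}\label{lem:leading}
Fix $i$, and let $W$ be a representation of $G_\cO$ such that $W^{\xi_c}\to W_{N_i}$ is injective for all $c$. If $\pi\subset\cInd W$ satisfies $J_i\pi=0$, then $\Wh(\pi)=0$.
\end{lemma}
\begin{proof}
Suppose that $f\in\pi$ has nonzero class $[f]=\sum_\lambda[\varpi^\lambda\otimes v_\lambda]$, with $v_\lambda\in W^{\xi^\lambda}$. For every large enough compact open subgroup $U'=(U'\cap H_i)(U'\cap\oN_i)$ of $U$, the vector
\[
f'=\int_{U'}\xi(u)^{-1}\sum_\lambda u\varpi^\lambda\otimes v_\lambda\,du
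\]
equals $\int_{U'}\xi(u)^{-1}uf\,du$. So it lies in $\pi$ and has image zero in $J_i(\cInd W)$.

Grade $\cInd_{H_{i,\cO}}^{H_i}W_{N_i}$ by the valuation of the determinant of the first block. The image of $g\otimes v$ is homogeneous, and its degree is the valuation of the determinant of the lattice $g\cO^n\cap K^i$. For $g=\varpi^\lambda\left(\begin{smallmatrix}1&0\\A&1\end{smallmatrix}\right)$ this lattice is $\varpi^\lambda\{v\in\cO^i:Av\in\cO^{n-i}\}$. The degree is therefore at least $\lambda_1+\dots+\lambda_i$, with equality exactly when $A$ is integral. The group $U'\cap H_i$ preserves degrees.

Among the $\lambda$ with $v_\lambda\ne0$, keep those for which $\lambda_1+\dots+\lambda_i$ is minimal. The component of the image of $f'$ in this degree is
\[
\int_{U'\cap H_i}\xi(u)^{-1}\sum_{\lambda\text{ minimal}}\epsilon_\lambda\,u\varpi^\lambda\otimes\bar v_\lambda\,du .
\]
Here $\bar v_\lambda\neq0$ is the image of $v_\lambda$ in $W_{N_i}$, and the units $\epsilon_\lambda$ come from volumes and the modulus character. By \eqref{eq:iwasawa} for $H_i$, this component has nonzero Whittaker class. This is a contradiction.
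\end{proof}

\section{Characters of $T$ and the local Langlands correspondence}\label{sec:characters}

In this section we attach numerical invariants and a family of Weil representations to a character of $T$. We also record the results on the local Langlands correspondence which we use.

\subsection{Invariants of a character}

\begin{setup}\label{setup}
Let $\theta\colon T\to\Lambda^\times$ be a smooth character whose restriction to $T^1$ comes from a $\Zl$-valued character.
\end{setup}

Since $T^1$ is pro-$p$, the condition is automatic if $\Lambda$ has connected spectrum. In general it holds after writing $\Lambda$ as a finite product, so nothing is lost. As $T_\cO=\F_{q^n}^\times\times T^1$, the restriction $\theta|_{T_\cO}$ is a specialization of the \emph{universal character} with the same restriction to $T^1$. The latter takes values in $\Lambda^u=\Zl[\F_{q^n}^\times]$.

\begin{notation}
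Let $\chi_j=\theta/(\theta\circ\varphi^{-j})$, viewed as a character of $T_\cO$. Let $I_j\subset\Lambda$ be the ideal generated by all $\chi_j(t)-1$, and let $a_j$ be the least $a\geq1$ such that $\chi_j$ is trivial on $T^a$. Put
\[
r=a_1+\dots+a_{n-1}.
\]
From now on $\xi=\xi_c$ with $c_j=\varpi^{-a_j}$.
\end{notation}

We have $I_j=I_{n-j}$ and $a_j=a_{n-j}$. If $a_j>1$ then $I_j=\Lambda$, because $\zeta-1\in\Zl^\times$ for every $p$-power root of unity $\zeta\neq1$. The quotient of $\Lambda^u$ by any sum of the $I_j$ is zero or the group ring of a cyclic group, so it is reduced and has no $\ell$-torsion.

Suppose $I_i=0$. Then $\chi_{i+j}=\chi_j$, and $\theta|_{T_\cO}$ factors through the norm to $K_g$, where $g=\gcd(i,n)$. Composing with the norm from $K_m$ gives a character $\theta_m$ of $\cO_{K_m}^\times$ for each multiple $m$ of $g$. It has the same $a_j$ and $I_j$ as $\theta$. Objects attached to $(\mathbf{GL}_m,\theta_m)$ carry a subscript $m$. For instance, $r=r_i+r_{n-i}+1$ when $0<i<n$.

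\subsection{The local Langlands correspondence}

Let $\LL$ be the bijection from irreducible $k$-representations of $\cW_K$ to irreducible supercuspidal $k$-representations of general linear groups. By Vignéras \cite{Vig01}, if an integral $\Ql$-representation $\rho$ has irreducible reduction $\bar\rho$, then $\LL(\rho)$ reduces to $\LL(\bar\rho)$. For any $\rho$ with composition factors $\rho_1,\dots,\rho_s$, put
\[
\Pi(\rho)=\LL(\rho_1)\times\dots\times\LL(\rho_s).
\]
Its composition factors do not depend on the ordering. Its $\Wh$ is one-dimensional \cite[III.1]{Vig96}, so exactly one of them is generic. We call this one $\pi^{\gen}(\rho)$.

If $\theta\colon T\to k^\times$ is in general position, then $\sigma(\theta)$ is irreducible by Mackey theory, and $\LL(\sigma(\theta))$ has central character $\theta|_{K^\times}$. Embed $T_\cO$ in $G_\cO$. An element of $T_\cO$ is \emph{very regular} if its image in $\F_{q^n}$ has trivial Galois stabilizer.

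\begin{theorem}[{Henniart \cite{Hen92}; see \cite[Theorem 1.3, Lemma 1.8]{BW13}}]\label{thm:henniart}
For $\theta\colon T\to\Ql^\times$ in general position, consider the function $S_\theta=\sum_{\gamma\in\Gal(L/K)}\theta\circ\gamma$ on very regular elements.
\begin{itemize}
\item[(1)] On very regular elements, the character of $\LL(\sigma(\theta))$ is $S_\theta$ or $-S_\theta$.
\item[(2)] Let $\theta'$ be in general position, with $\theta'=\theta$ on $K^\times$ and $S_{\theta'}=\pm S_\theta$. Then $\theta'$ is Galois conjugate to $\theta$, except possibly when $n=2$, $q=3$ and $\theta|_{T^1}$ is Galois invariant.
\end{itemize}
\end{theorem}

\subsection{The companion family}

Fix a geometric Frobenius $\Phi\in\cW_K$ with $\rec_K(\Phi)=\varpi$. Compatibility of reciprocity with transfer gives $\rec_{K_m}(\Phi^m)=\varpi$ for all $m$.

\begin{construction}
Put $z_0=1$ and
\[
\tB=\Lambda[z_1,\dots,z_{n-1},z_n^{\pm1}]/(I_jz_j:0<j<n),\qquad B_\theta=\tB/(z_n-\theta(\varpi)).
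\]
Identify $B_\theta[\Phi^{\pm1}]$ with the representation of $\cW_K$ compactly induced from the character $\theta\circ\rec_L$ of inertia. Inertia acts on $\Phi^j$ through $\theta\circ\varphi^j$. The relations $I_jz_j=0$ therefore make
\[
f_\theta=\sum_{j=0}^n(-1)^jz_j\Phi^{n-j}
\]
an eigenvector for inertia. So $\rho_\theta=B_\theta[\Phi^{\pm1}]/(f_\theta)$ is a representation of $\cW_K$, free of rank $n$. At the origin $\Phi^n$ acts by $(-1)^{n-1}\theta(\varpi)$, and $\rho_\theta$ specializes to $\sigma(\theta)$.
\end{construction}

\begin{notation}\label{not:field}
Let $\Lambda=k$ and write $n=de$, where $e$ is the order of the stabilizer of $\theta$. Then $I_j=0$ if $d\mid j$, and $I_j=k$ otherwise. We identify
\begin{equation}\label{eq:symmetric}
\tB=k[y_1^{\pm1},\dots,y_e^{\pm1}]^{S_e},
\end{equation}
where $z_{dm}$ is the $m$-th elementary symmetric function. For $y\in k^\times$, extend $\theta_d$ to a character $\theta_{d,y}$ of $K_d^\times$ by $\varpi\mapsto y$. It is in general position, and we put $\pi_y=\LL(\sigma(\theta_{d,y}))$. The $\pi_y$ are the distinct unramified twists of $\pi_1$.

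The category of $k$-representations of $G$ decomposes according to the inertial class of the supercuspidal support \cite{Ren10,SS16}. Let $\fs$ be the block containing the products $\pi_{y_1}\times\dots\times\pi_{y_e}$.
\end{notation}

At the point $x$ of $B_\theta$ with coordinates $y_1,\dots,y_e$ we have $f_\theta=\prod_j(\Phi^d-(-1)^{d-1}y_j)$. As $\Phi^d$ commutes with the action of inertia, $\rho_{\theta,x}$ has composition factors $\sigma(\theta_{d,y_j})$. Thus
\begin{equation}\label{eq:Pi}
\Pi(\rho_{\theta,x})=\pi_{y_1}\times\dots\times\pi_{y_e}.
\end{equation}

\section{Cohomology at finite level}\label{sec:finite}

We keep Setup \ref{setup} and fix $h\ge1$ such that $\theta$ is trivial on $T^h$. In \S\ref{ss:spaces} and \S\ref{ss:flags} we describe the spaces and their local systems. In \S\ref{ss:gauss} we compute the unipotent eigenspaces of the cohomology, and in \S\ref{ss:boundary} its coinvariants under the $N_i$.

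\subsection{The spaces and their isotypic parts}\label{ss:spaces}

Let $\bW$ be the perfect ring scheme over $\overline{\F}_q$ whose points are $\cO_{\breve K}/\varpi^h$, with its Frobenius $\varphi$. In the coordinates of \cite{CI21}, the truncated Deligne--Lusztig space of \cite{CI23,Low24} is
\[
\dot X_h=\{v\in\bW^n:\det(v,\varphi v,\dots,\varphi^{n-1}v)\in(\cO/\varpi^h)^\times\}.
\]
The group $G_h$ acts linearly, and $T_h$ acts freely by scalars. The quotient $X_h=\dot X_h/T_h$ is the preimage in $\mathbb P^{n-1}(\bW)$ of the complement of the rational hyperplanes in $\mathbb P^{n-1}$. Let $\cF$ be the rank one local system on $X_h$ obtained from this torsor and $\theta$. Put
\[
C=C(\theta)=\RG(\dot X_h,\Z_\ell)\otimes^{\eL}_{\Z_\ell[T_h],\theta}\Lambda=\RG(X_h,\cF).
\]
The maps $X_{h+1}\to X_h$ are affine space bundles, so $C$ does not depend on $h$.

In arguments with sheaves we replace $\Lambda$ by a quotient of $R[\F_{q^n}^\times]$ over which the characters involved are defined, with $R$ finite over $\Z_\ell$. The resulting statements about complexes and their top cohomology pass to $\Lambda$ by extension of scalars. We ignore Tate twists.

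\begin{lemma}\label{lem:trace}
Let $\Lambda=k$. Then $C$ and $\RG_c(\dot X_h,k)_{\eL\theta}$ have the same class in the Grothendieck group of $G_h$. If $k=\Ql$, a very regular $g$ has trace $\sum_\gamma\theta(\gamma g)$ on this class.
\end{lemma}
\begin{proof}
The character of $G_h\times T_h$ on $[H_c^\bullet(\dot X_h,\Ql)]$ is integer valued \cite[3.3]{DL76}, hence self-dual. Poincaré duality gives the first claim over $\Ql$, and reduction modulo $\ell$ gives it over $\Fl$.

The trace formula is in \cite[Theorem 11.2]{CI21}; we recall the argument. By \cite[3.2]{DL76}, the Lefschetz number of $(g,t^{-1})$ can be computed on the fixed points of its prime-to-$p$ part. These lie on an eigenline of $g$. They form either the empty set or a $T_h$-torsor on which $g$ acts by some $\gamma g$. So the Lefschetz number is $|T_h|\cdot\#\{\gamma:\gamma g=t\text{ in }T_h\}$.
\end{proof}

\subsection{A partial compactification}\label{ss:flags}

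A character $\eta$ of $T_h$ and the Lang torsor $\lambda\mapsto\varphi^n(\lambda)/\lambda$ define a multiplicative local system $\cL_\eta$ on $\bW^\times$. We have $\varphi^*\cL_\eta=\cL_{\eta\circ\varphi}$. Composing a character with a norm does not change its local system, so $\cL_{\theta_m}=\cL_\theta$. Similarly, for $c\in\varpi^{-h}\cO$, the character $\Psi(c\,\cdot)$ and the torsor $u\mapsto\varphi(u)-u$ define a local system $\cA_c$ on $\bW$. We write $\cL(f)$ for the pullback of $\cL$ along $f$.

Let $\oX_h$ be the space of complete flags $F_1\subset\dots\subset F_n=\bW^n$ of direct summands with $\varphi F_j\subset F_{j+1}$. Let $Y\to\oX_h$ be the $(\bW^\times)^n$-torsor of bases $v_j$ of the $F_j/F_{j-1}$. On $Y$ we define $G_h$-invariant functions $t_1,\dots,t_{n-1}\in\bW$ and $s\in\bW^\times$ by
\[
\varphi(v_j)=t_jv_{j+1},\qquad \varphi(v_1\wedge\dots\wedge v_n)=s\cdot v_1\wedge\dots\wedge v_n .
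\]
Taking $v_j=\varphi^{j-1}v$ identifies $\dot X_h$ with the locus $t_1=\dots=t_{n-1}=s=1$. It identifies $X_h$ with the open subset of $\oX_h$ where all $t_j$ are units.

Take a point $(v_j)$ of $Y$ above $X_h$. The rescaled point $(\lambda_jv_j)$ lies in $\dot X_h$ if and only if
\[
\lambda_{j+1}=t_j\varphi(\lambda_j)\quad(0<j<n),\qquad \frac{\varphi^n(\lambda_1)}{\lambda_1}=s^{-1}\prod_{j=1}^{n-1}\frac{t_j}{\varphi^{n-j}(t_j)} .
\]
Hence the pullback of $\cF$ to $Y$ is, $G_h$-equivariantly,
\begin{equation}\label{eq:sheaf}
\cL_\theta(s^{-1})\otimes\bigotimes_{j=1}^{n-1}\cL_{\chi_j}(t_j).
\end{equation}

Let $\cU_h\subset\oX_h$ be the big cell, consisting of the flags $F_j=u\langle\mathbf e_1,\dots,\mathbf e_j\rangle$ with $u$ lower triangular unipotent. The condition defining $\oX_h$ says that $u^{-1}\varphi(u)-1$ is supported on the subdiagonal. For the section $v_j=u\mathbf e_j$ of $Y$ we have $s=1$, and the subdiagonal entries are $t_j=\varphi(u_{j+1,j})-u_{j+1,j}$. By Lang's theorem,
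\begin{equation}\label{eq:chart}
(t_1,\dots,t_{n-1})\colon\cU_h\longrightarrow\bW^{n-1}
\end{equation}
is a torsor under the image $U_h$ of $U_\cO$ in $G_h$. The local system attached to it by $\xi_c$ is $\boxtimes_j\cA_{c_j}$.

The coordinates of a point of $\dot X_h$ are $\F_q$-linearly independent modulo $\varpi$, so the leading minors of $(v,\varphi v,\dots,\varphi^{n-1}v)$ are units. Thus $X_h\subset\cU_h$, and it is the preimage of $(\bW^\times)^{n-1}$. By \eqref{eq:sheaf} and the Künneth formula,
\begin{equation}\label{eq:kunneth}
C^{\xi_c}\cong\Gamma_1(c_1)\otimes^{\eL}_\Lambda\dots\otimes^{\eL}_\Lambda\Gamma_{n-1}(c_{n-1}),\qquad \Gamma_j(c_j)=\RG(\bW^\times,\cL_{\chi_j}\otimes\cA_{c_j}).
\end{equation}
This applies when all $b(c_j)\le h$. For other $c$ the eigenspace is zero.

\subsection{Gauss sums}\label{ss:gauss}

\begin{lemma}\label{lem:gauss}
Let $c\in\varpi^{-h}\cO$, and write $a=a_j$, $b=b(c)$, $\chi=\chi_j$.
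\begin{itemize}
\item[(1)] If $b=a$, then $\Gamma_j(c)\cong\Lambda[-a]$. Moreover, the derived direct image $\cK_j$ of $\cL_\chi\otimes\cA_c$ under the reduction map $\bW^\times\to\bA^1$ satisfies $\RG_c(\bA^1,\cK_j)\xrightarrow{\sim}\RG(\bA^1,\cK_j)$.
\item[(2)] If $a=1$ and $b=0$, then $\Gamma_j(c)$ is the complex $\Lambda\xrightarrow{\chi(\zeta)-1}\Lambda$ in degrees $0$ and $1$, for any generator $\zeta$ of $\F_{q^n}^\times$.
\item[(3)] In all other cases $\Gamma_j(c)=0$.
\end{itemize}
In particular $\Gamma_j(c)\cong\Gamma_{n-j}(c)$.
\end{lemma}
\begin{proof}
The sheaf is pulled back from level $\max(a,b)$ along an affine space bundle, so we may assume $h=\max(a,b)$. Let $h=1$. If $b=0$, we have the cohomology of a tame rank one sheaf on $\Gm$, which gives (2). If $b=1$, the sheaf is tame at $0$ and totally wild at $\infty$, of Swan conductor one. Its cohomology is $\Lambda[-1]$ and its derived direct image has zero stalk at $\infty$ \cite[Sommes trig., \S4]{Del77}. This gives (1).

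Let $h\ge2$. The dual sheaf is of the same kind, so by duality we may work with compact supports. Put $A=1+\varpi^{h-1}\bW\cong\mathbb G_a$. On a coset $tA$, both $\cL_\chi$ and $\cA_c$ restrict to Artin--Schreier sheaves. The first does not depend on $t$, and is nontrivial exactly when $a=h$. The second is trivial if $b<h$. If $b=h$ it is nontrivial, and its isomorphism class determines the reduction $\bar t\in\Gm$. A nontrivial Artin--Schreier sheaf on $\mathbb G_a$ has no cohomology, so (3) follows. For $a=b$ we see that the direct image with compact supports on $\Gm$ is supported on at most one point. By duality so is $\cK_j$, which gives the second claim of (1).

It remains to find the rank and the degree when $a=b=h$. Substituting $(tu,t)$ for the two variables gives
\[
\RG_c(\cL_\chi\otimes\cA_c)\otimes^{\eL}\RG_c(\cL_{\chi^{-1}}\otimes\cA_{-c})\cong\RG_c\big(\bW^\times\times\bW^\times,\ \cL_\chi(u)\otimes\cA_c(t(u-1))\big).
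\]
We may let $t$ run over all of $\bW$. Indeed, for $t\in\varpi\bW$ the function $t(u-1)$ is constant on the cosets $uA$, so such $t$ contribute nothing. Integration over $t\in\bW$ now gives zero unless $u=1$, so the product is $\Lambda[-2a]$. Over every residue field of $\Lambda$ both factors lie in degrees $\geq a$, because $\bW^\times$ is perfectly smooth and affine of dimension $a$. Both are perfect complexes, so both are $\Lambda[-a]$.

The last assertion follows from (1)--(3) and $\chi_{n-j}=\chi_j^{-1}\circ\varphi^j$.
\end{proof}

\begin{corollary}\label{cor:eigen}
The cohomology of $C$ vanishes above degree $r$, and $V=V(\theta):=H^r(C)$ commutes with change of coefficients. Moreover:
\begin{itemize}
\item[(1)] $V^{\xi_c}\cong\Lambda/\sum_{j:\,b(c_j)=0}I_j$ if $b(c_j)\in\{0,a_j\}$ for all $j$, and $V^{\xi_c}=0$ otherwise.
\item[(2)] For the universal character, $V$ has no $\ell$-torsion.
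\item[(3)] If $\Lambda=k$, then $H^m(C)\ne0$ exactly for $r-e<m\leq r$, and $C_{N_i}=0$ unless $d\mid i$.
\end{itemize}
\end{corollary}
\begin{proof}
By Lemma \ref{lem:detect}(2), vanishing and torsion can be tested on eigenspaces. These are given by \eqref{eq:kunneth} and Lemma \ref{lem:gauss}. In (3), the factor $\Gamma_j(0)$ has cohomology in degrees $0$ and $1$ for the $e-1$ indices $j$ divisible by $d$, and vanishes for the other indices.
\end{proof}

In particular $V^\xi$ is free of rank one. We fix a generator $w$ and call it the \emph{Whittaker vector}.

\subsection{Restriction to the boundary}\label{ss:boundary}

\begin{proposition}\label{prop:boundary}
Let $0<i<n$ and suppose $I_i=0$. Put $D=C_i\boxtimes^{\eL}C_{n-i}$.
\begin{itemize}
\item[(1)] There is an $H_{i,\cO}$-equivariant distinguished triangle $D\to C_{N_i}\to D[-1]\to D[1]$. In particular $V_{N_i}\cong V_i\boxtimes V_{n-i}$.
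\item[(2)] Each map $C^{\xi_c}\to C_{N_i}$ is injective on cohomology. The image of $w$ is a unit multiple of $w_i\otimes w_{n-i}$.
\item[(3)] For $g\in Q_\cO$, the image of $gw$ in $V_{\oN_{n-i}}$ is zero.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{The boundary.} Let $X'\subset\oX_h$ be the open subset where $t_j$ is a unit for all $j\neq i$, and let $\iota\colon X_h\to X'$ be the inclusion. At a point of $X'\setminus X_h$, the reduction of $F_i$ is rational. If we move it to the standard subspace, the point lands in $\cU_h$, by the argument with minors applied to this subspace and to the quotient. So the $G_h$-translates of $\cU_h$ cover $X'$. By \eqref{eq:chart}, $X'$ is perfectly smooth and $X'\setminus X_h$ is étale locally the hyperplane $\bar t_i=0$.

As $\chi_i=1$, formula \eqref{eq:sheaf} does not involve $t_i$. Hence $\cF'=\iota_*\cF$ is a local system, whose pullback to $Y$ is given by the same formula. The sheaf $R^1\iota_*\cF$ is the restriction of $\cF'$ to the boundary, and the higher direct images vanish. This identification is equivariant because $t_i$ is invariant.

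On the closed subset $t_i=0$ of the boundary, $F_i$ is stable under $\varphi$. This subset is thus a disjoint union of pieces $X_E$, indexed by the direct summands $E\subset(\cO/\varpi^h)^n$ of rank $i$. Restriction defines maps
\[
\res_E\colon C=\RG(X',R\iota_*\cF)\longrightarrow\partial_E:=\RG(X_E,R\iota_*\cF|_{X_E}),
\]
which are permuted by $G_h$. For $E_0=\langle\mathbf e_1,\dots,\mathbf e_i\rangle$, the piece $X_{E_0}$ is the product of the spaces $X_h$ for $\mathbf{GL}_i$ and $\mathbf{GL}_{n-i}$. Above it, $s$ is the product of the two corresponding functions. So \eqref{eq:sheaf} identifies the pullbacks to $Y$ of $\cF'|_{X_{E_0}}$ and $\cF_i\boxtimes\cF_{n-i}$, equivariantly for the stabilizer of $E_0$. The identification descends, since $Y$ is a torsor under a connected group. We obtain a triangle $D\to\partial_{E_0}\to D[-1]\to D[1]$. The pro-$p$ group $N_{i,\cO}$ acts trivially on $D$, so $\res_{E_0}$ factors through $C_{N_i}$.

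\emph{Proof of (1) and (2).} The preimage of $\{t_i=0\}$ in $\cU_h\cap X'$ is the union of the $X_E$ with $E\in U_hE_0$. The stabilizer of $E_0$ in $U_h$ is the image of $U\cap H_{i,\cO}$. Hence the $\xi_c$-eigenspace of $U_h$ on $\bigoplus_{E\in U_hE_0}\partial_E$ projects isomorphically onto the eigenspace $\partial_{E_0}^{\xi_c}$ of $U\cap H_{i,\cO}$. Push forward along \eqref{eq:chart}. In terms of \eqref{eq:kunneth}, the map $C^{\xi_c}\to\partial_{E_0}^{\xi_c}$ becomes the identity on the factors $j\ne i$, tensored with the map
\[
\RG(\bW^\times,\cA_{c_i})\longrightarrow\Lambda\oplus\Lambda[-1]
\]
to the stalk at $0\in\bW$ of the derived direct image. The source is zero unless $b(c_i)\le1$, and then the map can be computed on $\Gm\subset\bA^1$. For $b(c_i)=0$ it is an isomorphism. For $b(c_i)=1$ the source is $\Lambda[-1]$, and the map is an isomorphism on $H^1$ because $\RG(\bA^1,\cA_{c_i})=0$. So it is split injective in all cases, and $\res_{E_0}(w)$ generates $(V_i\boxtimes V_{n-i})^\xi$.

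It remains to show that $H^m(C)_{N_i}\to H^m(\partial_{E_0})$ is bijective. By Lemma \ref{lem:detect}(2) we may pass to the sum of the eigenspaces of $U\cap H_{i,\cO}$. The case $b(c_i)=0$ shows that the map is then surjective, and that its target is isomorphic to the sum of the $H^m(C)^{\xi_c}$ with $b(c_i)=0$. Conjugating $N_i$ to $\oN_{n-i}$ identifies its source with the sum of the $H^m(C)^{\xi_c}$ with $b(c_{n-i})=0$. These two finitely generated $\Lambda$-modules are isomorphic, since $\Gamma_j\cong\Gamma_{n-j}$. A surjection between them is therefore bijective.

\emph{Proof of (3).} We claim that $\res_E(w)=0$ for $E\notin U_hE_0$. Let $\cK$ be the derived direct image of $\cF$ on the proper space $\oX_1$. Since $X_h$ maps into $\cU_1$, we have $C=\RG(\oX_1,\cK)=\RG(\cU_1,\cK)$. Under the finite map $\cU_1\to\bA^{n-1}$, the $\xi$-part of the direct image of $\cK$ is $\boxtimes_j\cK_j$. Lemma \ref{lem:gauss}(1) thus shows that $w$ comes from $H_c^r(\cU_1,\cK)$. So $w$ restricts to zero in $H^r(\oX_1\setminus\cU_1,\cK)$. If $E\notin U_hE_0$, then $X_E$ maps into $\oX_1\setminus\cU_1$, and $\res_E$ factors through this restriction. The claim follows.

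Now let $E$ be spanned by the last $i$ basis vectors. By (1), $\res_E$ identifies $V_{\oN_{n-i}}$ with $H^r(\partial_E)$. For $g\in Q_\cO$ the summand $g^{-1}E$ lies in $\langle\mathbf e_2,\dots,\mathbf e_n\rangle$, so it is not in $U_hE_0$. Hence $\res_E(gw)=g\res_{g^{-1}E}(w)=0$.
\end{proof}

\begin{corollary}\label{cor:V}
For any $\theta$ the following hold.
\begin{itemize}
\item[(1)] $V_{N_i}\cong V_i\boxtimes V_{n-i}$, where the right side is formed over $\Lambda/I_i$.
\item[(2)] The vector $w$ generates $V$ over $\Lambda[G_\cO]$.
\item[(3)] $(\Lambda[Q_\cO]w)_{\oN_j}=0$ for all $j$.
\end{itemize}
\end{corollary}
\begin{proof}
By Corollary \ref{cor:eigen}(1), the ideal $I_i=I_{n-i}$ kills all eigenspaces of $V_{\oN_{n-i}}$. So it kills $V_{\oN_{n-i}}$ and $V_{N_i}$. Parts (1) and (3) now follow from Proposition \ref{prop:boundary} over $\Lambda/I_i$.

We prove (2) by induction on $n$. Put $V''=V/\Lambda[G_\cO]w$. Since $w_i\otimes w_{n-i}$ generates $V_i\boxtimes V_{n-i}$, we have $V''_{N_i}=0$ for all $i$. So $V''$ has no degenerate eigenvectors. The other nonzero eigenspaces of $V$ are translates of $\Lambda w$, so they vanish in $V''$ too. By Lemma \ref{lem:detect}(2), $V''=0$.
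\end{proof}

\section{Cohomology of the whole Deligne--Lusztig space}\label{sec:whole}

As in \cite[\S6.4]{Low24}, we let $Z$ act on $C$ through $\theta$ and define
\[
\RG(\dot X,\Lambda)_{\eL\theta}=\cInd_{ZG_\cO}^GC,\qquad M(\theta)=\cInd_{ZG_\cO}^GV,
\]
and likewise with compact supports. It is convenient to leave the action of $\varpi\in Z$ free. So we put $\tM=\cInd_{G_\cO}^GV$, and then $M(\theta)=\tM/(\varpi-\theta(\varpi))$. We grade $\tM$ by $\deg(g\otimes v)=\val\det g$ and write $w$ for $1\otimes w$. By \eqref{eq:iwasawa} and Corollaries \ref{cor:eigen} and \ref{cor:V},
\begin{equation}\label{eq:WhM}
\Wh(\tM)\cong\bigoplus_{\lambda_1\le\dots\le\lambda_n}\Lambda\Big/\sum_{j:\,\lambda_j<\lambda_{j+1}}I_j,\qquad
J_i\tM\cong\tM_i\boxtimes\tM_{n-i}\quad\text{over }\Lambda/I_i .
\end{equation}
The summand $\lambda$ has degree $\sum\lambda_j$, and $[w]$ generates the summand $\lambda=0$.

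In \S\ref{ss:quotients} we show that $[w]$ detects all quotients of $\tM$. We treat coefficient fields in \S\ref{ss:general} and \S\ref{ss:fields}, and arbitrary coefficients in \S\ref{ss:integral}. The main result is assembled in \S\ref{ss:main}, and \S\ref{ss:euler} returns to Euler characteristics.

\subsection{Quotients are generic}\label{ss:quotients}

\begin{proposition}\label{prop:generic}
Let $f\colon\tM\to\pi$ be a map of $\Lambda[G]$-modules with $[f(w)]=0$ in $\Wh(\pi)$. Then $f=0$.
\end{proposition}
\begin{proof}
Put $W=\Lambda[Q_\cO]w$ and $\mathcal S=\cInd_{Q_\cO}^QW\subset\tM$. The module $\mathcal S$ is spanned by translates of $W$ under lower triangular matrices, and these normalize each $\oN_j$. So $\mathcal S_{\oN_j}=0$ by Corollary \ref{cor:V}(3). That corollary also shows that $W$ has no degenerate eigenvectors. Hence $\Wh(\mathcal S)$ is spanned by $[w]$, by \eqref{eq:iwasawa} for $Q$ and Corollary \ref{cor:eigen}(1). As $\Wh$ is exact, $\Wh(f(\mathcal S))=0$. Lemma \ref{lem:detect}(1) gives $f(\mathcal S)=0$, so $f(w)=0$. But $w$ generates $\tM$ by Corollary \ref{cor:V}(2).
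\end{proof}

\subsection{Characters in general position}\label{ss:general}

\begin{proposition}\label{prop:general}
Let $\Lambda=k$ and let $\theta$ be in general position. Then $M(\theta)\cong\LL(\sigma(\theta))$.
\end{proposition}
\begin{proof}
The case $n=1$ is clear. In general all $I_j$ equal $k$, so by \eqref{eq:WhM} the representation $M(\theta)$ has no Jacquet modules and one-dimensional $\Wh$. By Lemma \ref{lem:detect}(1), each of its nonzero subquotients has nonzero $\Wh$. So it is irreducible and cuspidal.

Let $k=\Ql$. We identify $M(\theta)$ by Henniart's method, as in \cite{BW13,CI23}. Being induced from $ZG_\cO$, it is invariant under twisting by an unramified character of order $n$. Hence $M(\theta)\cong\LL(\sigma(\theta'))$ for some $\theta'$ in general position, and central characters give $\theta'=\theta$ on $K^\times$. A very regular $g$ lies in only one conjugate of $ZG_\cO$, so the character of $M(\theta)$ at $g$ is its trace on $V$ \cite[Lemma 1.4, Theorem 3.1]{BW13}. This trace is $(-1)^rS_\theta(g)$, by Corollary \ref{cor:eigen}(3) and Lemma \ref{lem:trace}. Theorem \ref{thm:henniart} shows that $\theta'$ is conjugate to $\theta$, outside its exceptional case.

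In the exceptional case $n=2$ and $\theta=\theta''\cdot(\eta\circ N_{L/K})$, with $\theta''$ trivial on $T^1$. Multiplication by the locally constant function $\eta(\det(v,\varphi v))^{-1}$ on $\dot X_h$ gives $M(\theta)\cong M(\theta'')\otimes(\eta\circ\det)$. So we may assume $h=1$. Then $V$ is the cuspidal representation of $\mathbf{GL}_2(\F_3)$ with character $-S_\theta$ on regular elliptic elements, and the claim is \cite[\S19.1, \S34.4]{BH06}.

Let $k=\Fl$ and let $\tilde\theta$ be the Teichmüller lift of $\theta$ to $\Zl$. All its ideals $I_j$ equal $\Zl$, so $V(\tilde\theta)$ has free eigenspaces and no torsion. Thus $M(\tilde\theta)$ is a finitely generated lattice in $\LL(\sigma(\tilde\theta))$, with reduction $M(\theta)$. Since $\sigma(\tilde\theta)$ has irreducible reduction $\sigma(\theta)$, Vignéras's theorem finishes the proof, as in \cite{Low24}.
\end{proof}

\subsection{Arbitrary characters over a field}\label{ss:fields}

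We use Notation \ref{not:field}. By Proposition \ref{prop:general}, $\tM_d$ is a free $k[y^{\pm1}]$-module with fibres $\pi_y$, where $y$ acts as $\varpi$.

\begin{proposition}\label{prop:block}
Let $\Lambda=k$. For every $m$, the representation $\cInd_{G_\cO}^GH^m(C)$ lies in the block $\fs$.
\end{proposition}
\begin{proof}
Let $\pi$ be its component outside $\fs$, which is finitely generated. We use induction on $e$. If $e=1$, only $m=r$ occurs, and the irreducible quotients of $\tM$ are the $\pi_y$. So $\pi=0$.

Let $e>1$. If $d\nmid i$, then $J_i\pi=0$ by Corollary \ref{cor:eigen}(3). Suppose $d\mid i$ and $J_i\pi\neq0$. Being finitely generated, $J_i\pi$ has an irreducible quotient $\tau\boxtimes\tau'$. By Proposition \ref{prop:boundary}(1) and induction, $\tau\in\fs_i$ and $\tau'\in\fs_{n-i}$. Frobenius reciprocity gives a nonzero map from $\pi$ to $\tau\times\tau'\in\fs$, which is impossible. So all Jacquet modules of $\pi$ vanish. By Proposition \ref{prop:boundary}(2), Lemma \ref{lem:leading} applies with $i=d$ and gives $\Wh(\pi)=0$. Hence $\pi=0$.
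\end{proof}

Now let $k=\Ql$. Through \eqref{eq:symmetric}, the ring $\tB$ is the Bernstein centre of $\fs$ \cite[VI.10]{Ren10}. It therefore acts on $\tM$, with $z_n$ acting as $\varpi$. The Bernstein centre is compatible with Jacquet functors, so the action on $J_i\tM$ is through
\begin{equation}\label{eq:Delta}
\Delta_i\colon\tB/I_i\tB\longrightarrow\tB_i\otimes\tB_{n-i},\qquad z_m\mapsto\sum_az_a\otimes z_{m-a}.
\end{equation}
This formula makes sense for any $\Lambda$, with the target formed over $\Lambda/I_i$.

The operator $z_m$ is homogeneous of degree $m$. Indeed, scaling the part of degree $j$ by $\alpha^j$ is an isomorphism from $\tM$ to its twist by $\alpha^{\val\det}$, and this twist multiplies $z_m$ by $\alpha^m$.

\begin{proposition}\label{prop:char0}
Let $\Lambda=\Ql$. Then $\tM$ is flat over $\tB$, and $\Wh(\tM)$ is free with basis $[w]$. The fibre $\tM_x$ at the point with coordinates $y_1,\dots,y_e$ has the same composition factors as $\pi_{y_1}\times\dots\times\pi_{y_e}$.
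\end{proposition}
\begin{proof}
The representation $\tM_d^{\boxtimes e}$ is a finitely generated projective generator of its block. By Bernstein's theorem \cite[VI.10]{Ren10}, so is $P=\tM_d\times\dots\times\tM_d$. Since $\tM$ is finitely generated and projective, it is a summand of a finite sum of copies of $P$. The module $\Wh(P)=\Wh(\tM_d)^{\otimes e}$ and the invariants of $P$ under any compact open subgroup are finite projective over $k[y_1^{\pm1},\dots,y_e^{\pm1}]$. This ring is free of rank $e!$ over $\tB$. So $\Wh(\tM)$ and the invariants of $\tM$ are finite projective over $\tB$.

The fibre $\tM_x$ is admissible and finitely generated, so it has finite length. Its composition factors have cuspidal support $\{\pi_{y_j}\}$. By \eqref{eq:WhM}, its Jacquet module for $\mathbf{GL}_d^e$ is $\tM_d^{\boxtimes e}\otimes_{\tB,x}k$, of length $e!$. If no ratio $y_j/y_{j'}$ equals $q^d$, then $\pi_{y_1}\times\dots\times\pi_{y_e}$ is irreducible \cite{BZ77}, and its Jacquet module also has length $e!$. So it is isomorphic to $\tM_x$. Such points are dense, and traces of Hecke operators on both sides are regular functions of the $y_j$. This gives the last claim for all $x$.

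It follows that $\Wh(\tM)$ has rank one. By Proposition \ref{prop:generic}, $[w]$ is nonzero in every fibre, so it is a basis.
\end{proof}

\subsection{Arbitrary coefficients}\label{ss:integral}

For the universal character, $\tM$ has no $\ell$-torsion, and $\tM[1/\ell]$ is a finite product of representations as in Proposition \ref{prop:char0}. So $\tB[1/\ell]$ acts on $\tM[1/\ell]$. We show that this action respects the congruences between the factors.

\begin{proposition}\label{prop:integral}
For the universal character, $\tB$ preserves $\tM$. Hence, by extension of scalars, $\tB$ acts on $\tM$ for every $\Lambda$ and $\theta$. The $\tB$-module $\Wh(\tM)$ is free with basis $[w]$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=1$ being clear.

\emph{The action.} Let $\Lambda=\Lambda^u$ and $0<m<n$. Choose $\nu$ with $\ell^\nu z_m\tM\subset\tM$, and let $f\colon\tM\to\tM/\ell^\nu$ be the map induced by $\ell^\nu z_m$. We must show that $f=0$. By \eqref{eq:WhM}, \eqref{eq:Delta} and induction, $z_m$ preserves every $J_i\tM$. So all Jacquet modules of the image of $f$ vanish.

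Fix $i$. By Proposition \ref{prop:boundary}(2) over $\Lambda/(\ell^\nu,I_i)$, Lemma \ref{lem:leading} applies to the image of $f$ in $\tM/(\ell^\nu,I_i)$. It shows that $[f(w)]\in I_i\Wh(\tM/\ell^\nu)$. In \eqref{eq:WhM}, the ideal $I_i$ kills the summands with $\lambda_i<\lambda_{i+1}$. As $i$ was arbitrary, $[f(w)]$ only involves summands with $\lambda_1=\dots=\lambda_n$. Their degrees are divisible by $n$, whereas $[f(w)]$ is homogeneous of degree $m$. Hence $[f(w)]=0$, and $f=0$ by Proposition \ref{prop:generic}.

This gives the action for all $\Lambda$. On $J_i\tM$ it is still given by \eqref{eq:Delta}.

\emph{Injectivity of $\beta\mapsto\beta[w]$.} Let $\Lambda$ be arbitrary. The ring $\tB$ is a direct sum indexed by the monomials in $z_1,\dots,z_{n-1},z_n^{\pm1}$. The coefficients of a monomial lie in $\Lambda/\sum I_j$, the sum being over those $j<n$ for which $z_j$ occurs.

We first note that $\Delta_i$ is injective. Grade its target by the degree in the first factor. The leading term of $\Delta_i(z_m)$ is $z_m\otimes1$ for $m\le i$, and $z_i\otimes z_{m-i}$ for $m\geq i$. So distinct monomials have distinct leading terms. A monomial and its leading term have the same module of coefficients, because $I_m\equiv I_{m-i}$ modulo $I_i$. This proves injectivity.

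Suppose $\beta[w]=0$. By Proposition \ref{prop:generic}, $\beta$ kills $\tM$, so $\Delta_i(\beta)$ kills $[w_i]\otimes[w_{n-i}]$. By induction $\Delta_i(\beta)=0$. Thus $\beta\in I_i\tB$ for all $i$, which forces $\beta\in\Lambda[z_n^{\pm1}]$. The classes $z_n^j[w]$, $j\in\Z$, are linearly independent by \eqref{eq:WhM}, so $\beta=0$.

\emph{Surjectivity.} It suffices to take $\Lambda=\Lambda^u$. The cokernel is $\ell$-power torsion by Proposition \ref{prop:char0}. It has no $\ell$-torsion, because $\Wh(\tM)$ has none and the map is injective over $\Lambda^u/\ell$. So it is zero.
\end{proof}

\begin{lemma}\label{lem:admissible}
The representation $\tM$ is admissible over $\tB$.
\end{lemma}
\begin{proof}
It suffices to treat the universal character. All objects descend to $R[\F_{q^n}^\times]$, where $R$ is the ring of integers of a large enough finite extension of $\mathbb Q_\ell^{\mathrm{nr}}$. We work over this ring, so that $\tB$ is noetherian.

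Take one of the finitely many $R$-valued specializations of the character, with its integers $d$ and $e$. Let $M^\circ$ be the torsion-free quotient of the corresponding $\tM_d$. It is compactly induced from a lattice. By Proposition \ref{prop:general}, only finitely many double cosets modulo $\varpi^\Z$ support vectors fixed by a given compact open subgroup. So $M^\circ$ is admissible over $R[y^{\pm1}]$, and the $e$-fold product $M^\circ\times\dots\times M^\circ$ is admissible over $\tB$.

By \eqref{eq:WhM} and Frobenius reciprocity, $\tM$ maps $\tB$-linearly to the direct sum of these products. Over $\Ql$, each component of the kernel lies in its block $\fs$ and has zero Jacquet module for $\mathbf{GL}_d^e$, so it vanishes. Since $\tM$ has no torsion, the map is injective, and $\tM$ is admissible.
\end{proof}

\begin{lemma}\label{lem:modfibre}
Let $\Lambda=\Fl$. The fibre $\tM_x$ at the point with coordinates $y_1,\dots,y_e$ has finite length and the same composition factors as $\pi_{y_1}\times\dots\times\pi_{y_e}$.
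\end{lemma}
\begin{proof}
Replace $\theta$ by its Teichmüller lift to $\Zl$. Each $I_j$ is then $0$ or $\Zl$, according as $d$ divides $j$ or not, so \eqref{eq:symmetric} holds over $\Zl$. Choose lifts $\tilde y_j$ of the $y_j$ with no ratio equal to $q^d$, and let $\tilde x$ be the resulting $\Zl$-point. The fibre $\tM_{\tilde x}$ is finitely generated and admissible, and it reduces to $\tM_x$. By Proposition \ref{prop:char0}, $\tM_{\tilde x}[1/\ell]$ is the irreducible representation $\pi_{\tilde y_1}\times\dots\times\pi_{\tilde y_e}$.

For any $c$, the $(U,\xi_c)$-coinvariants of $\tM$ are the Whittaker coinvariants of a Jacquet module. By \eqref{eq:WhM} and Proposition \ref{prop:integral}, they are zero or isomorphic to some $\tB_{n_1}\otimes\dots\otimes\tB_{n_s}$. This is the ring of invariants of a Young subgroup of $S_e$ in $\Zl[y_1^{\pm1},\dots,y_e^{\pm1}]$, which is free over $\tB$. So all coinvariants of $\tM_{\tilde x}$ are free over $\Zl$, and $\tM_{\tilde x}$ has no torsion by Lemma \ref{lem:detect}(1).

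Thus $\tM_{\tilde x}$ is an integral structure in $\pi_{\tilde y_1}\times\dots\times\pi_{\tilde y_e}$. Inducing lattices in the factors gives another one, which reduces to $\pi_{y_1}\times\dots\times\pi_{y_e}$. We conclude by the Brauer--Nesbitt principle \cite[II.5.11]{Vig96}.
\end{proof}

\subsection{Main result}\label{ss:main}

\begin{theorem}\label{thm:main}
Let $K$, $n$ and $\ell\ne p$ be arbitrary, and let $\theta\colon T\to\Lambda^\times$ be as in Setup \ref{setup}. The complex $\RG(\dot X,\Lambda)_{\eL\theta}$ has no cohomology above degree $r$. Its cohomology $M(\theta)$ in degree $r$ commutes with change of coefficients, and:
\begin{itemize}
\item[(1)] $\End_{\Lambda[G]}M(\theta)=B_\theta$, and $M(\theta)$ is a co-Whittaker $B_\theta[G]$-module.
\item[(2)] For every $x\colon B_\theta\to k$, the fibre $M(\theta)_x$ has the same composition factors as $\Pi(\rho_{\theta,x})$. Its unique irreducible quotient is $\pi^{\gen}(\rho_{\theta,x})$.
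\item[(3)] Let $\theta$ be the universal character, extended to $T$ by sending $\varpi$ to an invertible variable. Then $B_\theta$ is reduced and has no $\ell$-torsion, and $M(\theta)$ is torsion-free over $B_\theta$.
\item[(4)] Let $\Lambda=k$. The cohomology is nonzero exactly in the degrees $r-e+1,\dots,r$, and each of its irreducible subquotients occurs in some $\Pi(\rho_{\theta,x})$. For $\pi$ irreducible, $\Hom_G(M(\theta),\pi)$ is one-dimensional if $\pi$ is one of the $\pi^{\gen}(\rho_{\theta,x})$, and is zero otherwise.
\item[(5)] Let $\Lambda=k$ and let $\theta$ be in general position. Then $\RG(\dot X,k)_{\eL\theta}\cong\LL(\sigma(\theta))[-r]$. The same holds for $\RG_c(\dot X,k)_{\eL\theta}$ up to an even shift.
\end{itemize}
\end{theorem}
\begin{proof}
The opening assertions are Corollary \ref{cor:eigen}.

(1) We have $M(\theta)=\tM\otimes_{\tB}B_\theta$. It is admissible by Lemma \ref{lem:admissible}, and its $\Wh$ is free with basis $[w]$ by Proposition \ref{prop:integral}. By Proposition \ref{prop:generic}, every nonzero quotient has nonzero $\Wh$, and $f\mapsto[f(w)]$ embeds $\End_{\Lambda[G]}M(\theta)$ in $B_\theta\cdot[w]$. So every endomorphism comes from a unique element of $B_\theta$.

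(2) After a change of coefficients we may assume $\Lambda=k$. The composition factors are given by Proposition \ref{prop:char0}, Lemma \ref{lem:modfibre} and \eqref{eq:Pi}. Exactly one of them is generic, and every irreducible quotient is generic by (1).

(3) Here $B_\theta$ and $M(\theta)$ are the objects $\tB$ and $\tM$ over $\Lambda^u$. Neither has $\ell$-torsion. After inverting $\ell$, the ring is a product of rings \eqref{eq:symmetric}, and the module is flat by Proposition \ref{prop:char0}.

(4) The first sentence follows from Corollary \ref{cor:eigen}(3) and Proposition \ref{prop:block}, as $\varpi$ acts by $\theta(\varpi)$. By Proposition \ref{prop:generic}, $\Hom_G(M(\theta),\pi)$ embeds in $\Wh(\pi)$, which has dimension at most one. If it is nonzero, $B_\theta$ acts on it through a point $x$. Then $\pi$ is a quotient of $M(\theta)_x$, and (2) applies.

(5) The first claim is (4) with Proposition \ref{prop:general}. By Poincaré duality, $\RG_c(\dot X_h,k)_{\eL\theta}$ is a shifted dual of $C(\theta^{-1})$, so it lies in the single degree $2h(n-1)-r$. By Lemma \ref{lem:trace}, its cohomology is the irreducible representation $V$.
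\end{proof}

\subsection{A version with Euler characteristics}\label{ss:euler}

Let $\psi\colon T\to\Fl^\times$ be any smooth character, and write $[\RG_c(\dot X_h,\Fl)_{\eL\psi}]=\sum_Sm_S[S]$ with $S$ irreducible. Following \cite[\S6.6]{Low24}, we say that $[H_c^\bullet(\dot X,\Fl)_{\eL\psi}]$ is \emph{defined} if $\cInd_{ZG_\cO}^GS$ has finite length whenever $m_S\neq0$. It is then the class $\sum_Sm_S[\cInd_{ZG_\cO}^GS]$.

\begin{theorem}\label{thm:euler}
The class $[H_c^\bullet(\dot X,\Fl)_{\eL\psi}]$ is defined if and only if $\psi$ lifts to a character $T\to\Zl^\times$ in general position. In that case
\[
[H_c^\bullet(\dot X,\Fl)_{\eL\psi}]=(-1)^r\,[\pi^{\gen}(\sigma(\psi))],
\]
and $\pi^{\gen}(\sigma(\psi))$ is cuspidal. It is supercuspidal if and only if $\psi$ itself is in general position.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:trace} we may work with $[C]$. Suppose that $\psi$ has a lift in general position. Then $(-1)^r[C]$ is the reduction of a genuine representation, whose only eigenspaces are a line for $\xi$ and its translates. By Lemma \ref{lem:detect}(2) this reduction is irreducible. Its compact induction is irreducible, as in the first paragraph of the proof of Proposition \ref{prop:general}. So the class is defined.

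Conversely, suppose that the class is defined, and let $m_S\neq0$. If $S$ had a degenerate eigenvector, $\Wh(\cInd_{ZG_\cO}^GS)$ would be infinite-dimensional by \eqref{eq:iwasawa}. This contradicts finite length. Since $S$ occurs in $H^\bullet(C)$, Lemmas \ref{lem:detect}(2) and \ref{lem:gauss} now give $S^\xi\neq0$. But $H^\bullet(C)^\xi$ is the line spanned by $w$, which generates $V$. So $S$ is the unique irreducible quotient of $V$, and $[C]=(-1)^r[S]$.

The representation $\pi=\cInd_{ZG_\cO}^GS$ has no Jacquet modules and one-dimensional $\Wh$, so it is irreducible and cuspidal. The space $\Wh(\cInd_{G_\cO}^GS)$ lies in degrees divisible by $n$. By Proposition \ref{prop:generic}, the surjection $\tM\to\cInd_{G_\cO}^GS$ therefore kills $z_m\tM$ for $0<m<n$. So $\pi$ is a quotient of the fibre of $M(\psi)$ at the origin, and $\pi=\pi^{\gen}(\sigma(\psi))$ by Theorem \ref{thm:main}(2). Its supercuspidal support consists of $e$ representations $\pi_y$, so it is supercuspidal exactly when $e=1$.

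It remains to find a lift in general position. For $e=1$ take the Teichmüller lift $\tilde\psi$. Let $e>1$, and let $o$ be the order of $q^d$ in $\F_\ell^\times$. This is the number of twists of $\pi_y$ by integral powers of $|\det|$. The classification of cuspidal representations gives $e=o\ell^u$ for some $u\geq0$ \cite[III.5.14]{Vig96}, \cite[\S6]{MS14}.

Let $\eta$ be a character of $\F_{q^n}^\times$ whose order is the full $\ell$-part of $q^n-1$, extended trivially on $\varpi$ and $T^1$. Let $e'$ be a proper divisor of $e$. If $o\nmid e'$, then $\ell$ divides $q^n-1$ but not $q^{de'}-1$. If $o\mid e'$, then $(q^n-1)/(q^{de'}-1)\equiv e/e'\equiv0$ modulo $\ell$. In both cases $\varphi^{de'}$ does not fix $\eta$. Since $\tilde\psi$ and $\eta$ have coprime orders, the stabilizer of $\tilde\psi\eta$ is the intersection of their stabilizers. So $\tilde\psi\eta$ is a lift of $\psi$ in general position.
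\end{proof}

\end{document}
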